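\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\covol}{{\rm covol}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The density conjecture by counting matrices]{The density conjecture for principal congruence subgroups by counting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Assing and Blomer that the principal congruence subgroups of $\SL_n(\Z)$ satisfy Sarnak's spherical density conjecture. The proof works for every level and rests on an elementary count of pairs of integer matrices. It also gives a uniform bound for the number of integer matrices with given characteristic polynomial.
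\end{abstract}

\maketitle

\section{Introduction}

\subsection{The density hypothesis}

According to the Ramanujan conjecture, a cusp form on ${\rm GL}(n)$ is tempered at every place. A density theorem is a statistical substitute for this prediction. It allows exceptions, but shows that they become scarcer as they move away from the tempered spectrum. Sarnak \cite{Sa, SX} proposed a precise rate of decay, namely the one that leaves room for a single exception at the position of the trivial representation.

Let $n\geq 2$, let $\Gamma(q)\subseteq \SL_n(\Z)$ be the principal congruence subgroup of level $q$, and let $\mathcal{V}_q$ be its index. Let $\mathcal{F}=\mathcal{F}_{\Gamma(q)}(M)$ be a maximal orthonormal set of Hecke--Maa{\ss} cusp forms on $\Gamma(q)\backslash \SL_n(\R)/{\rm SO}_n(\R)$ whose archimedean spectral parameter has norm at most $M$. At a place $v\nmid q$ of $\Q$, possibly $v=\infty$, each $\varpi\in\mathcal{F}$ has Langlands parameters $\mu_{\varpi,v}(1),\ldots,\mu_{\varpi,v}(n)$, which are purely imaginary in the tempered case. Put
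\[
\sigma_{\varpi,v}=\max_j|\Re\mu_{\varpi,v}(j)|,\qquad N_v(\sigma,\mathcal{F})=\#\{\varpi\in\mathcal{F}\mid \sigma_{\varpi,v}\geq\sigma\}.
\]

\begin{theorem}\label{thm1}
Let $q\in\N$ be arbitrary, and let $v\nmid q$ be a place of $\Q$. For $M\geq 1$, $\sigma\geq0$ and $\eps>0$ we have
\[
N_v(\sigma,\mathcal{F})\ll_{v,\eps,n} M^{2n^2}\,\mathcal{V}_q^{\,1-\frac{2\sigma}{n-1}+\eps}.
\]
\end{theorem}

For squarefree $q$, and with an unspecified power of $M$, this is the main result of Assing and Blomer \cite[Theorem 1.1]{AB}, who built on Blomer's work \cite{Bl} for $\Gamma_0(q)$. Assing, Blomer and Nelson \cite{ABN} later treated all $q$, and also improved the exponent beyond Sarnak's conjecture. Both proofs start from the Kuznetsov formula. On the geometric side they need sharp bounds for ramified Kloosterman sets. On the spectral side they need lower bounds for real and $p$-adic Whittaker functions, the construction of supercuspidal representations, and a bound for the adjoint $L$-function at $1$.

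The proof given here uses none of these tools, and the prime factorization of $q$ plays no role in it. It does not recover the improved exponent of \cite{ABN}.

\subsection{Two counting problems}

Write $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$, and $\|.\|$ for the operator norm. For $Q\geq1$ let $G_Q$ be the set of $x\in G$ such that all nonzero vectors of the lattice $x\Z^n$ have length at least $1/Q$. The arithmetic content of Theorem \ref{thm1} is the following bound.

\begin{theorem}\label{thm2}
Let $m,q\in\N$ be coprime and $Q,X\geq1$. For $x,y\in G$ let $\mathcal{N}(x,y)$ be the number of pairs $A,B\in\Mat_n(\Z)$ with
\[
\det A=\det B=m,\quad A\equiv B\ ({\rm mod}\ q),\quad \|xAy^{-1}\|,\ \|xBy^{-1}\|\leq X.
\]
Then
\[
\int_{G_Q/\Gamma}\int_{G/\Gamma}\mathcal{N}(x,y)\dd y\dd x\ll_{\eps,n}(QX)^{\eps}\Big(X^{n(n-1)}+\frac{X^{2n(n-1)}}{q^{n^2-1}}\Big).
\]
\end{theorem}

The main step towards Theorem \ref{thm2} has a second consequence.

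\begin{theorem}\label{thm3}
Let $H\geq1$, and let $P\in\Z[z]$ be monic of degree $n$. The number of $Y\in\Mat_n(\Z)$ with $\|Y\|\leq H$ and characteristic polynomial $P$ is $O_{\eps,n}(H^{n(n-1)/2+\eps})$, uniformly in $P$.
\end{theorem}

This bound was conjectured in \cite{HOS}. Habegger \cite{Ha} proved it in a sharper form for $n=3$, and Browning, Gundlach and Sawin \cite{BGS} approached the uniform problem for general $n$ by Fourier analysis. For fixed $P$, an asymptotic formula is given by Luo, Song and Zeng \cite{LSZ}.

\subsection{The methods}

We return to the strategy of Sarnak and Xue \cite{SX}, which deduces a density theorem from a count of lattice points. For compact quotients this implication is studied in general in \cite{GK, Lu}. The obstacle in higher rank has been the count itself, which in \cite{AB} is derived from the density theorem.

To prove Theorem \ref{thm2} we write $B=A+qC$ and sort the pairs by the minimal polynomial $f$ of $CA^{-1}$. There are few possible $f$. For $n=2$ this is the observation in \cite{SX} that traces in $\Gamma(q)$ are congruent to $2$ modulo $q^2$. For given $f$ we attach to each pair a weighted family of flags, generated from vectors by repeated application of $CA^{-1}$. Relative to such a flag, $A$ is triangular and $C$ has at most one nonzero diagonal below the main one. The sum over flags unfolds the integrals over $x$ and $y$, and the unipotent integrations then turn the lattice point count into the volume of a box, with no error term.

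Several of these ideas have a history. Our weights are terms of the mirabolic Eisenstein series at its pole, and unfolding the geometric side of a trace formula against this series is due to Jacquet and Zagier \cite{JZ}. Averaging over the base point is Bhargava's method \cite{Bh}, and our computation in Iwasawa coordinates is similar in spirit to its refinement in \cite{SSSV}. Flags and unipotent averages also appear in \cite{LSZ}, where the flags are invariant and the polynomial is fixed. The normal form of $(A,C)$ is the Hessenberg--triangular form of numerical linear algebra \cite{MS}.

\subsection{The numerology}

The critical size in Theorem \ref{thm2} is $X^n=q^{n+1}$. Put
\begin{equation}\label{Dr}
D_r=\sum_{i=2}^r(n+1-i),\qquad\text{so that}\quad D_1=0,\quad D_n=\tfrac12n(n-1).
\end{equation}
Up to factors $q^{\eps}$, there are then at most $q^{D_r}$ polynomials $f$ of degree $r$, and each of them accounts for at most $X^{n(n-1)}q^{-D_r}$ pairs. Hence no degree contributes more than the diagonal $A=B$. On the spectral side a form $\varpi$ receives the weight $X^{n(n-1)}X^{2n\sigma_{\varpi,v}}$, and passing from $\Gamma(q)$ to $\Gamma$ costs a factor $\mathcal{V}_q$. Thus $\sum_{\varpi}q^{2(n+1)\sigma_{\varpi,v}}$ is essentially bounded by $\mathcal{V}_q$, which is the density conjecture.

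\medskip

\textbf{A roadmap:} Section \ref{sec2} lists the standard facts that we use. Section \ref{sec3} provides test functions that detect non-tempered parameters. The heart of the paper is Section \ref{sec4}, where Theorems \ref{thm2} and \ref{thm3} are proved. Theorem \ref{thm1} follows in Section \ref{sec5}.

\section{Basic notation}\label{sec2}

\subsection{Conventions, coordinates and measures}

Implied constants may depend on $n$ and $\eps$, and $c$ denotes a positive constant depending only on $n$. The values of $c$ and $\eps$ may change from line to line. We have $q^{n^2-1}\ll\mathcal{V}_q\leq q^{n^2-1}$.

Let $K={\rm SO}_n(\R)$, let $T\subseteq G$ be the group of positive diagonal matrices $a={\rm diag}(a_1,\ldots,a_n)$, and let $U$ be the group of unipotent upper triangular matrices. In the Iwasawa coordinates $x=kau$ we use the Haar measure $\dd x=\delta(a)\dd k\dd a\dd u$, where $K$ has volume $1$ and
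\[
\delta(a)=\prod_{i<j}\frac{a_i}{a_j},\qquad \dd a=\prod_{i<n}\frac{\dd a_i}{a_i},\qquad \dd u=\prod_{i<j}\dd u_{ij}.
\]
The first $i$ columns of $x$ generate a lattice of covolume $a_1\cdots a_i$, and every nonzero vector of $x\Z^n$ has length at least $\min_i a_i$. The cube $\mathcal{U}=\{u\mid 0\leq u_{ij}<1\text{ for }i<j\}$ is a fundamental domain for $U(\Z)$ acting on $U(\R)$ from either side. Every coset $x\Gamma$ meets the Siegel set
\[
\mathfrak{S}=\{kau\mid u\in\mathcal{U},\ a_i\leq2a_{i+1}\text{ for }i<n\}
\]
at least once and at most $O(1)$ times \cite[\S\S1, 4]{Bo}.

\subsection{Automorphic forms}

By transposing the argument we regard $\varpi\in\mathcal{F}$ as a function on $K\backslash G/\Gamma(q)$, of norm $1$ in $L^2(G/\Gamma(q))$. Its parameters enter only through the following two formulas.

If $\kappa$ is a continuous, compactly supported, bi-$K$-invariant function on $G$, then (see \cite[Chapter IV]{He})
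\begin{equation}\label{selberg}
\int_G\kappa(xy^{-1})\varpi(y)\dd y=\tilde\kappa(\mu_{\varpi,\infty})\,\varpi(x),
\end{equation}
where for $\mu\in\mathbb{C}^n$ with $\mu_1+\ldots+\mu_n=0$ the spherical transform is
\[
\tilde\kappa(\mu)=\int_T a_1^{-\mu_1}\cdots a_n^{-\mu_n}\,\delta(a)^{1/2}\int_{U(\R)}\kappa(au)\dd u\dd a.
\]
For $(m,q)=1$ let $\Delta(m)$ be the set of integer matrices of determinant $m$ that are congruent to ${\rm diag}(1,\ldots,1,m)$ modulo $q$. The Hecke eigenvalues are given by
\begin{equation}\label{hecke}
\begin{split}
\sum_{A\in\Delta(m)/\Gamma(q)}\varpi(m^{-1/n}xA)&=m^{(n-1)/2}\lambda_{\varpi}(m)\varpi(x),\\
\sum_{\nu\geq0}\lambda_{\varpi}(p^{\nu})z^{\nu}&=\prod_{j=1}^n\big(1-p^{\mu_{\varpi,p}(j)}z\big)^{-1}\qquad(p\nmid q);
\end{split}
\end{equation}
see \cite[Chapter V]{Ma}. Other conventions replace the parameters by their negatives, or shift the $\mu_{\varpi,p}(j)$ by a common imaginary number that depends on the adelic lift. Neither change affects $\sigma_{\varpi,v}$.

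By unitarity, the real parts of the $\mu_{\varpi,v}(j)$ are symmetric about $0$ and bounded by $(n-1)/2$. We order the parameters so that $\Re\mu_{\varpi,v}(1)=\sigma_{\varpi,v}$.

\section{Bounds for spherical transforms}\label{sec3}

At a finite place we argue as in \cite[Lemma 4]{Bl}. Multiply the power series in \eqref{hecke} by $\prod_{j\geq2}(1-p^{\mu_{\varpi,p}(j)}z)$ and compare coefficients of $z^{\nu}$. This writes $p^{\nu\mu_{\varpi,p}(1)}$ as a linear combination of at most $n$ values $\lambda_{\varpi}(p^j)$, $j\leq\nu$, with coefficients $O_p(1)$. Hence
\begin{equation}\label{finite}
\sum_{1\leq p^j\leq Z}|\lambda_{\varpi}(p^j)|^2\gg_p Z^{2\sigma_{\varpi,p}}\qquad(Z\geq1).
\end{equation}

We need an archimedean counterpart. For a symmetric matrix $E$ let $\det_+E$ be $\det E$ if $E$ is positive definite, and $0$ otherwise. For $t\in\R$ define
\[
\kappa_t(g)={\det}_+\big(I_n-e^{-2t/n}gg^{\top}\big)^{(n-1)/2},\qquad \Psi_{\mu}(t)=e^{-(n-1)t/2}\,\tilde\kappa_t(\mu).
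\]
Then $0\leq\kappa_t\leq1$, and $\kappa_t(g)=0$ unless $\|g\|<e^{t/n}$. In particular $\Psi_{\mu}(t)=0$ for $t\leq0$.

\begin{lemma}\label{arch}
For $\varpi\in\mathcal{F}$, $\mu=\mu_{\varpi,\infty}$ and $L\geq0$ we have
\[
\int_L^{L+1}|\Psi_{\mu}(t)|^2\dd t\gg M^{2-2n^2}e^{2L\sigma_{\varpi,\infty}}.
\]
\end{lemma}

\begin{proof}
We start with a form of Gindikin's beta integral (cf.\ \cite[Chapter VII]{FK}). If $\alpha>0$ and $\beta$ runs over the real upper triangular matrices with given diagonal $\beta_1,\ldots,\beta_n$, then
\begin{equation}\label{beta}
\int{\det}_+(I_n-\beta\beta^{\top})^{\alpha}\prod_{i<j}\dd\beta_{ij}=c_{n,\alpha}\prod_{j=1}^n\max(0,1-\beta_j^2)^{\alpha+(n-1)/2}
\end{equation}
with $c_{n,\alpha}>0$. Indeed, write $\beta=\left(\begin{smallmatrix}\beta'&z\\0&\beta_n\end{smallmatrix}\right)$ and $E=I_{n-1}-\beta'\beta'^{\top}$. Taking a Schur complement, we see that $I_n-\beta\beta^{\top}$ is positive definite exactly when $E$ is positive definite and $z^{\top}E^{-1}z<1-\beta_n^2$. Its determinant is then $(1-\beta_n^2-z^{\top}E^{-1}z)\det E$. The integral over $z\in\R^{n-1}$ is therefore a constant times $(\det_+E)^{\alpha+1/2}\max(0,1-\beta_n^2)^{\alpha+(n-1)/2}$, and \eqref{beta} follows by induction on $n$.

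We apply \eqref{beta} with $\alpha=(n-1)/2$ and $\beta=e^{-t/n}au$, for which $\prod\dd\beta_{ij}=e^{-(n-1)t/2}\delta(a)^{1/2}\dd u$. Writing $\beta_j=e^{-t_j}$, so that $t_1+\ldots+t_n=t$, we obtain the convolution
\[
\Psi_{\mu}=c\,\psi_1*\cdots*\psi_n,\qquad\psi_j(t)=\mathbf{1}_{t>0}\,e^{\mu_jt}(1-e^{-2t})^{n-1}.
\]
By Euler's beta integral, the Laplace transform of $\Psi_{\mu}$ is $c/P(s)$, where
\[
P(s)=\prod_{j=1}^n\prod_{l=0}^{n-1}(s-\mu_j+2l).
\]
In other words, the distribution $P(\partial_t)\Psi_{\mu}$ is $c$ times the Dirac mass at $0$.

Fix a smooth function $\chi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Since $\Psi_{\mu}$ vanishes for $t\leq0$, we may test against $e^{-\mu_1t}\chi(t-L)$, and we get
\[
c=\int_{\R}\Psi_{\mu}(t)\,e^{-\mu_1t}\,\big(P(\mu_1-\partial_t)\chi\big)(t-L)\dd t.
\]
One of the $n^2$ factors of $P(\mu_1-\partial_t)$ is $-\partial_t$. Hence $P(\mu_1-\partial_t)\chi$ is supported in $[0,1]$ and bounded by $O(M^{n^2-1})$. As $\Re\mu_1=\sigma_{\varpi,\infty}\geq0$, the Cauchy--Schwarz inequality gives the lemma.
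\end{proof}

Differential operators are used in a similar way to isolate the dominant exponent of a Whittaker function in \cite[Section 5]{Bl}.

\section{Pairs of matrices}\label{sec4}

Let $m\in\N$, and let $f\in\Q[z]$ be monic of degree $1\leq r\leq n$. Let $\mathcal{P}_f$ be the set of pairs $A,C\in\Mat_n(\Z)$ such that $\det A=m$ and $CA^{-1}$ has minimal polynomial $f$. If $\mathcal{P}_f$ is not empty, then $f$ has coefficients in $\Z[1/m]$ by Gau{\ss}' lemma. Recall the notation \eqref{Dr}.

\begin{prop}\label{fibre}
Let $Q,X\geq1$ and $\eta>0$. Let $\mathcal{N}_f(x,y)$ be the number of $(A,C)\in\mathcal{P}_f$ with
\begin{equation}\label{size}
\|xAy^{-1}\|\leq X,\qquad\|xCy^{-1}\|\leq\eta X.
\end{equation}
Then, uniformly in $m$ and $f$,
\[
\int_{G_Q/\Gamma}\int_{G/\Gamma}\mathcal{N}_f(x,y)\dd y\dd x\ll(QX)^{\eps}X^{n(n-1)}\,\eta^{D_r}(1+\eta)^{D_n-D_r+\eps}.
\]
\end{prop}

The proof occupies the next three subsections. We may assume $m\leq X^n$, since otherwise there are no pairs to count.

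\subsection{Adapted flags}

Let $Y\in\Mat_n(\Q)$, let $W\subsetneq\Q^n$ be a $Y$-stable subspace, and let $g$ be the minimal polynomial of $Y$ on $\Q^n/W$. We call $\xi\in\Q^n/W$ \emph{generic} if $\xi,Y\xi,\ldots,Y^{\deg g-1}\xi$ are linearly independent. The other vectors lie in the kernels of the maps $(g/\pi)(Y)$, where $\pi$ runs over the irreducible factors of $g$. Thus they are covered by at most $n$ proper subspaces.

A complete flag $V=(0=V_0\subset V_1\subset\ldots\subset V_n=\Q^n)$ is \emph{adapted} to $Y$ if it obeys the following rules for $1\leq i\leq n$.
\begin{itemize}
\item If $V_{i-1}$ is $Y$-stable, then $V_i/V_{i-1}$ is spanned by a generic vector.
\item Otherwise $V_i=V_{i-1}+YV_{i-1}$.
\end{itemize}
Both rules give $YV_{i-1}\subseteq V_i$. It follows inductively that the second rule raises the dimension by exactly one, so every sequence of generic choices produces an adapted flag. The \emph{type} of $V$ is the set $S$ of indices $i$ at which the first rule applies. If the minimal polynomial of $Y$ has degree $r$, then
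\begin{equation}\label{type}
S\cap\{1,\ldots,r\}=\{1\}.
\end{equation}

Let $R=cQ^{n-1}$ with $c$ sufficiently large. For $x=kau\in G$ put
\[
\omega_S(x)=\prod_{s\in S}\Big(\mathbf{1}_{a_s\leq R}\prod_{j\geq s}\frac{a_j}{a_s}\Big).
\]
Every complete flag in $\Q^n$ has the form $V=\gamma V^0$, where $\gamma\in\Gamma$ and $V^0$ is the standard flag. If $V$ is adapted of type $S$, we give it the weight $\omega(x,V)=\omega_S(x\gamma)$. This does not depend on the choice of $\gamma$.

\begin{lemma}\label{flags}
Uniformly in $x\in G_Q$ and $Y\in\Mat_n(\Q)$ we have
\[
\sum_{V\text{ adapted to }Y}\omega(x,V)\gg1.
\]
\end{lemma}

\begin{proof}
Suppose that the flag has been built up to a stable subspace $V_{s-1}$. Let $\Lambda$ be the projection of $x\Z^n$ to the orthogonal complement of $xV_{s-1}$, a lattice of rank $e=n+1-s$. Choosing $V_s$ means choosing a primitive generic vector $\pm\xi\in\Lambda$, and the factor of the weight with index $s$ is $\mathbf{1}_{|\xi|\leq R}\,\covol(\Lambda)|\xi|^{-e}$. As there are at most $n$ successive choices, it suffices to show
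\begin{equation}\label{epstein}
\sum_{\substack{\xi\in\Lambda\text{ primitive, generic}\\|\xi|\leq R}}\frac{\covol(\Lambda)}{|\xi|^{e}}\gg1.
\end{equation}

By Minkowski's second theorem, $x\Z^n$ contains $n$ independent vectors of length at most $\rho$, where $\rho\asymp Q^{n-1}$. Hence $\Lambda$ contains $e$ such vectors. So its covering radius is $O(\rho)$, and the balls of radius $R$ and $2R$ about $0$ both contain $\asymp R^e/\covol(\Lambda)$ points of $\Lambda$.

A proper subspace misses some $\xi_0\in\Lambda$ with $|\xi_0|\leq\rho$. Its translates by $j\xi_0$, $0\leq j\leq R/\rho$, are disjoint, so it contains only a proportion $O(\rho/R)$ of the lattice points in the smaller ball. Since $R/\rho$ is large, this ball contains $\gg R^e/\covol(\Lambda)$ generic vectors. Each of them is a multiple of a primitive generic $\xi$, and $\xi$ has at most $2R/|\xi|\leq2(R/|\xi|)^e$ nonzero multiples in the ball. This proves \eqref{epstein}.
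\end{proof}

\subsection{Reduced pairs}

We call $(A,C)\in\mathcal{P}_f$ \emph{reduced of type} $S$ if $A$ is upper triangular and $V^0$ is adapted to $Y=CA^{-1}$, of type $S$. Then $C_{ij}=0$ for $j<i-1$, and for $i\geq2$ the entry $C_{i,i-1}$ vanishes exactly when $i\in S$. We write
\[
d_i=A_{ii}\quad(1\leq i\leq n),\qquad h_i=C_{i,i-1}\quad(i\notin S).
\]
These are nonzero integers, and $d_1\cdots d_n=m$. With $\ell$ running over primes, put
\[
\theta(h)=\prod_{\ell\mid h,\ \ell\nmid m}\frac{n^n}{\ell}.
\]
By Rankin's trick we have
\begin{equation}\label{rankin}
\sum_{1\leq h\leq H}\theta(h)\leq H^{\eps}\prod_{\ell\mid m}\frac{1}{1-\ell^{-\eps}}\prod_{\ell\nmid m}\Big(1+\frac{n^n}{\ell(\ell^{\eps}-1)}\Big)\ll(Hm)^{\eps}.
\end{equation}

\begin{lemma}\label{rows}
Consider the reduced pairs of type $S$ for which the rows $i,\ldots,n$ of $A$ and the rows $i+1,\ldots,n$ of $C$ are prescribed.

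{\rm (a)} If $i\in S$, there are at most $2^n$ possibilities for row $i$ of $C$.

{\rm (b)} If $i\notin S$ and $h_i$ is also prescribed, then $C_{ii}$ lies in at most $\theta(h_i)|h_i|$ residue classes modulo $h_i$.
\end{lemma}

\begin{proof}
Let $A',C'$ be the submatrices with row and column indices $\geq i$, and put $Y'=C'A'^{-1}$. All rows of $Y'$ but the first are prescribed.

(a) Here $Y'$ is the map induced by $Y$ on $\Q^n/V^0_{i-1}$, and the first basis vector $\xi$ is generic. The minimal polynomial $g$ of $Y'$ is one of at most $2^n$ monic divisors of $f$. We claim that $g$ determines $Y'$, and hence row $i$ of $C$. Let $Y_1$ and $Y_2=Y_1+\xi\phi$ be two candidates with the same $g$, where $\phi$ is a row vector, and let $e=\deg g$. The identity $Y_2^l-Y_1^l=\sum_{0\leq j<l}Y_1^j\xi\phi Y_2^{l-1-j}$ gives
\[
0=g(Y_2)-g(Y_1)=\sum_{j=0}^{e-1}Y_1^j\xi\,\phi_j
\]
for certain row vectors $\phi_j$ with $\phi_{e-1}=\phi$. The vectors $Y_1^j\xi$ in this sum are linearly independent, so $\phi=0$.

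(b) Let $\ell\mid h_i$ and $\ell\nmid m$. Modulo $\ell$, the matrix $Y$ is block triangular with lower right block $Y'$. The eigenvalues of $Y'$ modulo $\ell$ are therefore roots of $f$ modulo $\ell$, which leaves at most $n^n$ values for its trace. The first diagonal entry of $Y'$ is $C_{ii}/d_i$, and the others are prescribed. So $C_{ii}$ lies in at most $n^n$ classes modulo $\ell$, and the Chinese remainder theorem gives the claim.
\end{proof}

\begin{lemma}\label{unipotent}
Fix $S$, the $d_i$, the $h_i$, and $a,b\in T$. The average over $u,w\in\mathcal{U}$ of the number of reduced pairs with these data and
\begin{equation}\label{size2}
\|a\,uAw\,b^{-1}\|\leq X,\qquad\|a\,uCw\,b^{-1}\|\leq\eta X
\end{equation}
is
\begin{equation}\label{box}
\ll\prod_{i<j}\frac{Xb_j}{a_i}\cdot\prod_{i\notin S}\Big(\theta(h_i)\prod_{j\geq i}\frac{\eta Xb_j}{a_i}\Big).
\end{equation}
\end{lemma}

\begin{proof}
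From \eqref{size2} we keep only the conditions
\begin{equation}\label{entries}
|(uAw)_{ij}|\leq\frac{Xb_j}{a_i}\quad(j>i),\qquad|(uCw)_{ij}|\leq\frac{\eta Xb_j}{a_i}\quad(i\notin S,\ j\geq i).
\end{equation}
We order the variables of summation and integration as follows. For $i=n,n-1,\ldots,1$ in turn, we list
\begin{itemize}
\item first the pairs $(A_{ij},u_{ij})$ for $j=i+1,\ldots,n$;
\item then, if $i\notin S$, the pairs $(C_{ij},w_{i-1,j})$ for $j=i,\ldots,n$;
\item or, if $i\in S$, row $i$ of $C$ together with (for $i>1$) row $i-1$ of $w$.
\end{itemize}
The entry $(uAw)_{ij}$ is the sum of $u_{ii'}A_{i'j'}w_{j'j}$ over $i\leq i'\leq j'\leq j$. The entry $(uCw)_{ij}$ is the analogous sum over $i'\geq i$ and $i'-1\leq j'\leq j$. Hence the entries in \eqref{entries} have the form
\[
(uAw)_{ij}=A_{ij}+d_ju_{ij}+(\ldots),\qquad(uCw)_{ij}=C_{ij}+h_iw_{i-1,j}+(\ldots),
\]
where $(\ldots)$ involves only the fixed data and variables earlier in the list. The restrictions in Lemma \ref{rows} also depend only on the fixed data and earlier variables.

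We now sum and integrate, starting from the end of the list. For an interval $J$, a nonzero integer $h$ and a residue class $z_0$ modulo $h$ we have
\[
\sum_{z\equiv z_0\,({\rm mod}\,h)}\ \int_0^1\mathbf{1}_J(z+h\tau)\dd\tau=\frac{|J|}{|h|},
\]
wherever $J$ is located. So each pair of variables contributes at most the length of its interval in \eqref{entries}, whatever the values of the earlier variables. For the pair $(C_{ii},w_{i-1,i})$ we may multiply this length by $\theta(h_i)$, by Lemma \ref{rows}(b). Each item of the third kind contributes at most $2^n$, by Lemma \ref{rows}(a). The product of these bounds is \eqref{box}.
\end{proof}

\subsection{Proof of Proposition \ref{fibre}}

Let $\Phi(x,y)$ be the number of reduced pairs satisfying \eqref{size}, where a pair of type $S$ is counted with weight $\omega_S(x)$. This function is right $U(\Z)$-invariant in each variable.

Let $(A,C)\in\mathcal{P}_f$, and let $V$ be adapted to $CA^{-1}$. If we write $V=\gamma V^0$ and $A^{-1}V=\gamma'V^0$ with $\gamma,\gamma'\in\Gamma$, then $(\gamma^{-1}A\gamma',\gamma^{-1}C\gamma')$ is reduced. Thus Lemma \ref{flags} shows for $x\in G_Q$ that
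\[
\mathcal{N}_f(x,y)\ll\sum_{\gamma,\gamma'\in\Gamma/U(\Z)}\Phi(x\gamma,y\gamma').
\]
We integrate, drop the condition $x\in G_Q$ on the right, and unfold. In the coordinates $x=kau$, $y=k'bw^{-1}$, the integral in the proposition is
\begin{equation}\label{unfolded}
\ll\int_T\int_T\delta(a)\delta(b)\int_{\mathcal{U}}\int_{\mathcal{U}}\Phi(au,bw^{-1})\dd u\dd w\dd a\dd b.
\end{equation}
We split $\Phi$ according to $S$, the $d_i$ and the $h_i$.

We first check that all variables have polynomial size. The diagonal and subdiagonal entries in \eqref{size2} give
\begin{equation}\label{diag}
\frac{a_j}{b_j}\leq X\quad(1\leq j\leq n),\qquad\frac{|h_i|a_i}{b_{i-1}}\leq\eta X\quad(i\notin S).
\end{equation}
Since $\prod_ja_j/b_j=1$, the first inequalities imply $b_j\leq X^{n-1}a_j$. Therefore $a_i\leq\eta X^na_{i-1}$ for $i\notin S$, while $a_i\leq R$ for $i\in S$. As $1\in S$ and $\det a=\det b=1$, it follows that all $a_j$, $b_j$ and $|h_i|$ lie in $[1/H,H]$, where $H=(2QX(1+\eta))^{c}$.

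Now we apply Lemma \ref{unipotent}. Put $D=\sum_{i\notin S}(n+1-i)$, and note that
\[
\prod_{i<j}\frac{b_j}{a_i}=\prod_{i\leq j}\frac{b_j}{a_i}=\big(\delta(a)\delta(b)\big)^{-1/2}.
\]
The product of \eqref{box} and $\delta(a)\delta(b)\omega_S(a)$ is therefore at most
\[
X^{D_n}(\eta X)^{D}\prod_{i\notin S}\theta(h_i)\cdot\prod_{s\in S}\prod_{j\geq s}\Big(\frac{a_s}{b_j}\cdot\frac{a_j}{a_s}\Big).
\]
In the double product, the index $s=1$ contributes $1$. The other indices contribute $D_n-D$ quotients $a_j/b_j$, and each of these is at most $X$ by \eqref{diag}. We are left with
\[
X^{n(n-1)}\eta^D\prod_{i\notin S}\theta(h_i).
\]
The integrals over $a$ and $b$ in \eqref{unfolded} cost $O((\log H)^{2n-2})$. There are $O(m^{\eps})$ choices for $S$ and the $d_i$, and the sums over the $h_i$ are bounded by \eqref{rankin}. Finally $D_r\leq D\leq D_n$ by \eqref{type}, so that $\eta^D\leq\eta^{D_r}(1+\eta)^{D_n-D_r}$. This completes the proof. \qed

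\subsection{Proof of Theorem \ref{thm2}}

Again we may assume $m\leq X^n$. Suppose that $(A,B)$ is counted by $\mathcal{N}(x,y)$ for some $x,y$. Write $B=A+qC$, and let $f(z)=\sum_{i=0}^rf_iz^{r-i}$ be the minimal polynomial of $CA^{-1}$. Then $(A,C)$ is counted by $\mathcal{N}_f(x,y)$ with $\eta=2/q$. It remains to count the possible $f$.

Let $g\in\Z[z]$ be the primitive polynomial with positive leading coefficient $g_0$ that is proportional to the minimal polynomial of $BA^{-1}=I_n+qCA^{-1}$. It determines $f$, since
\[
g(z)=\sum_{i=0}^rg_i(z-1)^{r-i},\qquad g_i=g_0f_iq^i.
\]
The $g_i$ are integers, $f_i\in\Z[1/m]$ and $(m,q)=1$. Hence $q^i\mid g_i$.

By Gau{\ss}' lemma, $g$ divides $\det(zA-B)$ in $\Z[z]$. The leading and constant coefficients of this determinant are $\pm m$, so $g_0$ and $g(0)$ divide $m$. For $|z|=1$ we have
\[
|\det(zA-B)|=|\det(z\,xAy^{-1}-xBy^{-1})|\leq(2X)^n.
\]
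So $g$ has Mahler measure at most $(2X)^n$, and consequently $g_i\ll X^n$. Since $g_1$ is determined by $g(0)$ and the other $g_i$, the number of possible $f$ of degree $r$ is
\[
\ll m^{\eps}\prod_{i=2}^r\Big(1+\frac{X^n}{q^i}\Big)\leq m^{\eps}q^{D_r}\Big(1+\frac{X^n}{q^{n+1}}\Big)^{n-1}.
\]
By Proposition \ref{fibre}, each of them contributes $O((QX)^{\eps}X^{n(n-1)}q^{-D_r})$ to the integral. Summing over $r$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{thm3}}

Fix a neighbourhood $\Omega$ of the identity in $G$ that injects into $G/\Gamma$ and on which $\|x\|,\|x^{-1}\|\leq2$. Then $\Omega\subseteq G_2$. Take $m=1$, $Q=2$, $X=4$ and $\eta=H$. For each $Y$ as in the theorem and all $x,y\in\Omega$, the pair $(I_n,Y)$ is counted by $\mathcal{N}_f(x,y)$, where $f$ is one of the at most $2^n$ monic divisors of $P$. Integrate over $\Omega\times\Omega$ and apply Proposition \ref{fibre}. \qed

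\section{The pretrace inequality}\label{sec5}

\subsection{Cutting off the cusps}

The next lemma is a quantitative form of the standard argument for the discreteness of the cuspidal spectrum. It is the only place where cuspidality is used.

\begin{lemma}\label{cusp}
There is $Q\ll(qM)^{n-1}$ such that $\int_{G_Q/\Gamma(q)}|\varpi(x)|^2\dd x\geq1/2$ for all $\varpi\in\mathcal{F}$.
\end{lemma}

\begin{proof}
Let $\nabla$ be the gradient for the invariant metric on $K\backslash G$, and put
\[
F(x)=\sum_{\gamma\in\Gamma/\Gamma(q)}|\varpi(x\gamma)|^2,\qquad F_1(x)=\sum_{\gamma\in\Gamma/\Gamma(q)}|\nabla\varpi(x\gamma)|^2.
\]
The integral of $F$ over $G/\Gamma$ is $1$. That of $F_1$ is the Laplace eigenvalue of $\varpi$, which is $O(M^2)$. For $L\geq2$ and $1\leq i<n$ let $\mathfrak{S}_i\subseteq\mathfrak{S}$ be the subset where $a_{i+1}>La_i$. A point of $\mathfrak{S}$ outside all $\mathfrak{S}_i$ satisfies $\min_ja_j\geq L^{1-n}$, so it lies in $G_Q$ for $Q=L^{n-1}$.

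Let $N_i\subseteq U$ be the abelian normal subgroup of matrices $\left(\begin{smallmatrix}I_i&*\\&I_{n-i}\end{smallmatrix}\right)$. For $x\in\mathfrak{S}_i$ and $\gamma\in\Gamma$, the function $z\mapsto\varpi(xz\gamma)$ on $N_i(\R)$ has period $q$ in each coordinate, and it has mean zero by cuspidality. Its derivative in the direction of an elementary matrix $E_{jl}$, $j\leq i<l$, is
\[
\ll\|xE_{jl}x^{-1}\|\,|\nabla\varpi(xz\gamma)|\ll L^{-1}|\nabla\varpi(xz\gamma)|.
\]
We apply the Poincar\'e inequality on the torus of side length $q$ and sum over $\gamma$. This gives
\[
\int_{N_i(\R)/N_i(\Z)}F(xz)\dd z\ll\frac{q^2}{L^2}\int_{N_i(\R)/N_i(\Z)}F_1(xz)\dd z.
\]
Now integrate over $x=kau\in\mathfrak{S}_i$. The integral over $u\in U(\R)/U(\Z)$ absorbs the average over $z$, and therefore
\[
\int_{\mathfrak{S}_i}F(x)\dd x\ll\frac{q^2}{L^2}\int_{\mathfrak{S}}F_1(x)\dd x\ll\Big(\frac{qM}{L}\Big)^2.
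\]
The lemma follows on taking $L=cqM$ with $c$ sufficiently large.
\end{proof}

\subsection{The final results}

\begin{prop}\label{mean}
Let $(m,q)=1$, $t\geq0$ and $me^t\leq3q^{n+1}$. Then
\[
\sum_{\varpi\in\mathcal{F}}|\lambda_{\varpi}(m)|^2\,|\Psi_{\mu_{\varpi,\infty}}(t)|^2\ll(qM)^{\eps}\,\mathcal{V}_q.
\]
\end{prop}

\begin{proof}
Put $X=(me^t)^{1/n}$ and
\[
\mathcal{K}(x,y)=\sum_{A\in\Delta(m)}\kappa_t(m^{-1/n}xAy^{-1}).
\]
For fixed $x$ this is a continuous, compactly supported function of $y\in G/\Gamma(q)$. By \eqref{selberg} and \eqref{hecke},
\[
\int_{G/\Gamma(q)}\mathcal{K}(x,y)\varpi(y)\dd y=X^{n(n-1)/2}\lambda_{\varpi}(m)\Psi_{\mu_{\varpi,\infty}}(t)\,\varpi(x).
\]
We apply Bessel's inequality in $y$ and integrate over $x\in G_Q/\Gamma(q)$, with $Q$ as in Lemma \ref{cusp}. The sum in the proposition is then at most
\[
\frac{2}{X^{n(n-1)}}\int_{G_Q/\Gamma}\int_{G/\Gamma}\ \sum_{\gamma,\gamma'\in\Gamma/\Gamma(q)}\mathcal{K}(x\gamma,y\gamma')^2\dd y\dd x.
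\]
Here $\mathcal{K}(x\gamma,y\gamma')$ is at most the number of $A\in\gamma\Delta(m)\gamma'^{-1}$ with $\|xAy^{-1}\|\leq X$. Each set $\gamma\Delta(m)\gamma'^{-1}$ lies in a single residue class modulo $q$, and for fixed $\gamma$ these classes are distinct. The inner sum is thus at most $\mathcal{V}_q\,\mathcal{N}(x,y)$. Since $X^{n(n-1)}\ll q^{n^2-1}$, the claim follows from Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $Z=q^{n+1}$. If $v=\infty$, we take $m=1$ in Proposition \ref{mean} and integrate over $\log Z\leq t\leq1+\log Z$. If $v=p$, we integrate over $0\leq t\leq1$ and sum over the $O(\log 2q)$ powers $m=p^j\leq Z$. By Lemma \ref{arch} and \eqref{finite}, in both cases
\[
\sum_{\varpi\in\mathcal{F}}Z^{2\sigma_{\varpi,v}}\ll_vM^{2n^2}q^{\eps}\,\mathcal{V}_q.
\]
The left hand side is at least $Z^{2\sigma}N_v(\sigma,\mathcal{F})$, and $Z\geq\mathcal{V}_q^{1/(n-1)}$. This proves the theorem.
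\end{proof}

\end{document}
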